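\documentclass[12pt,leqno,fleqn]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\avg}{avg}

\begin{document}
\title[Simplex Multipliers in the Full Range]{$L^p$ Estimates for Simplex Multipliers of Every Length in the Full Range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Muscalu, Tao, and Thiele obtain $L^p$ estimates for the simplex multipliers
\[
C_n:(f_1,\dots,f_n)\mapsto\int_{\xi_1<\dots<\xi_n}\prod_{j=1}^n\hat f_j(\xi_j)e^{2\pi ix\xi_j}\,d\vec\xi
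\]
in a range which stops well short of the one suggested by H\"older's inequality. We show that $C_n$ maps $L^{p_1}\times\dots\times L^{p_n}$ into $L^r$, $1/r=\sum 1/p_j$, for every $n\ge2$ and all $1<p_j<\infty$. The target range is therefore $1/n<r<\infty$. In particular, the ``Biest'' $C_3$ maps into $L^r$ for all $r>1/3$. The proof combines an exact recursion for the simplex symbol, a stopping time argument which replaces infinitely many nested scales by polynomially many, and a matrix energy adapted to sparse functions.
\end{abstract}

\section{Introduction}
Multipliers whose symbols are characteristic functions of simplexes have served as a test of time-frequency methods for over twenty years. See, for instance, \cite{DMT,Kes,LT,MTT1,MTT2}. They appear when solutions of AKNS systems are expanded in powers of the potential. The model family, written $C^{1,\dots,1}$ in \cite{Kes}, is
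\[
C_n(f_1,\dots,f_n)(x)=\int_{\xi_1<\dots<\xi_n}\prod_{j=1}^n\hat f_j(\xi_j)e^{2\pi ix\xi_j}\,d\vec\xi ,
\]
and by scaling the estimates one can hope for are
\begin{equation}\label{main}
\|C_n(f_1,\dots,f_n)\|_r\lesssim\prod_{j=1}^n\|f_j\|_{p_j},\qquad \frac1r=\sum_{j=1}^n\frac1{p_j}.
\end{equation}
The operator $C_2$ is a combination of the pointwise product and the bilinear Hilbert transform, and $C_3$ is the ``Biest''. The following results are due to Lacey and Thiele \cite{LT} and to Muscalu, Tao, and Thiele \cite{MTT1,MTT2}.

\begin{theorem}
Estimate \eqref{main} holds for $n=2$ when $1<p_1,p_2\le\infty$ and $2/3<r<\infty$; for $n=3$ in a polytope of exponents on which $r>2/5$; and for every $n$ when $p_1=\dots=p_n=2$.
\end{theorem}

Further estimates for all $n$ follow from the work of Do, Muscalu, and Thiele \cite{DMT} and Lyons \cite{Ly}. Kesler \cite{Kes} finds the sharp target ranges of two semi-degenerate simplex multipliers and points out that no such result is available in the non-degenerate case. Hu \cite{Hu} and Di Plinio \cite{DP} have recently proved weak type bounds for $n=2$ at $r=2/3$. The usual model sums are unbounded below that exponent \cite{Lac,DP}, and we know of no published estimate for $C_n$ in which $1/p_j+1/p_{j+1}>3/2$ for some $j$. Our main result is

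\begin{theorem}\label{MT}
Estimate \eqref{main} holds for every $n\ge2$ and all $1<p_1,\dots,p_n<\infty$.
\end{theorem}

This is the whole open range of exponents. At its corner, $C_2$ is not even of restricted weak type $(1,1,1/2)$ by \cite{AG}. We do not treat the endpoints $p_j\in\{1,\infty\}$, nor the multipliers $C^{\vec\alpha}$ of \cite{Kes} with other $\vec\alpha$.

The main difficulty lies in $n\ge3$. One cannot simply iterate a bilinear estimate, because the inner operators take values in $L^r$ with $r<1$ and are truncated at the scale of the outer ones. We work with sets whose measures lie between $1/\Delta$ and $\Delta$ and allow losses of $\Delta^\epsilon$. Local $L^2$ theory loses powers of $\Delta$, so it is used only to discard error terms. It shows that the infinitely many truncations of an inner operator can be replaced by $\Delta^{O(1)}$ of them, after which the Rademacher--Menshov argument costs only $\log\Delta$. What remains is a bilinear estimate near $L^1\times L^1\times L^\infty$, which is proved without wave packets.

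Several ideas are borrowed. The recursion in \S3 comes from the dynamics of sticky particles and resembles the flow tree formula of \cite{AP}. Rademacher--Menshov arguments entered the subject through \cite{Lac}. The use of a matrix energy under the heat flow follows the work on the triangular Hilbert transform in \cite{OAI} and the telescoping arguments of Kova\v c \cite{Kov} and Durcik \cite{Dur}, although we use no result from these papers. The decomposition into spread pieces is modeled on \cite{KM,KLM}.

The paper is organized as follows: \S2 records pointwise bounds by variational operators, \S3 contains the recursion, \S4 reduces Theorem \ref{MT} to the bilinear estimate, and \S5 proves that estimate.

\subsection*{Notation}
Implicit constants may depend on $n$, on fixed parameters such as $\epsilon$ and $C$, and on bounded subsets of $C_c^\infty$ to which bump functions belong. They never depend on $\Delta$, which is large. The constants in the exponents of $\Delta^{O(1)}$ and $\Delta^{O(\epsilon)}$ depend only on $n$. A quantity is \emph{polynomial} if it is bounded by a power of $\Delta$ which may depend on the fixed parameters. A set is \emph{small} if its measure is $\lesssim\Delta^{-\epsilon'}$ for some $\epsilon'>0$ depending on those parameters. We write $M$ for the Hardy--Littlewood maximal operator and $\chi_{x,\ell}(y)=\ell^{-1}(1+|y-x|/\ell)^{-N}$, where $N$ is as large as needed.

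\section{Pointwise Bounds by Variational Operators}
In \S\S2--4 we fix $f_j\in C_c^\infty(\R)$ with $|f_j|\le1_{E_j}$ and $\Delta^{-1}\le|E_j|\le\Delta$. For an interval $J$ set
\[
X_{j_1\dots j_m}(J;y)=\int_{\xi_1<\dots<\xi_m,\ \xi_i\in J}\ \prod_{i=1}^m\hat f_{j_i}(\xi_i)e^{2\pi iy\xi_i}\,d\vec\xi .
\]
Let $\varrho=11/5$, and let $\omega_y(J)$ be the supremum of
\[
\sum_k\Big(\sum_j|X_j(J_k;y)|^{\varrho}+\sum_{i,j}|X_{ij}(J_k;y)|^{\varrho/2}\Big)
\]
over finite families of disjoint intervals $J_k\subset J$. It is superadditive in $J$.

\begin{theorem}\label{Var}
For $1\le q<\infty$ we have $\int\omega_y(\R)^q\,dy\lesssim\sum_j\|f_j\|_{\varrho q}^{\varrho q}\lesssim\Delta$. Moreover, $|X_{j_1\dots j_m}(J;y)|\lesssim\omega_y(J)^{m/\varrho}$.
\end{theorem}

Indeed, for $\varrho\le p<\infty$ the $\varrho$-variation of $X_j$ is bounded on $L^p$ by \cite[Theorem 1.2]{OSTTW}, and the $\varrho/2$-variation of $X_{ij}$ is bounded from $L^p\times L^p$ to $L^{p/2}$ by \cite{DMT}. The second claim is Lyons' extension theorem \cite[Theorem 2.2.1]{Ly}, which applies since $2<\varrho<3$.

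\begin{lemma}\label{Smooth}
If $\Phi\in C_c^\infty(J^m)$ and $|\partial_1\cdots\partial_m\Phi|\lesssim|J|^{-m}$, then the bound $\omega_y(J)^{m/\varrho}$ persists when $\Phi(\vec\xi)$ is inserted in the integral defining $X_{j_1\dots j_m}(J;y)$.
\end{lemma}
\begin{proof}
Write $\Phi(\vec\xi)=\int\partial_1\cdots\partial_m\Phi(\vec c)\prod_i1_{c_i<\xi_i}\,d\vec c$. For fixed $\vec c$, cut $J$ at the points $c_i$. The integral becomes a sum of $O(1)$ products of iterated integrals over subintervals of $J$.
\end{proof}

\section{A Recursion for the Simplex Symbol}
A \emph{block} $B\subset\{1,\dots,n\}$ is a set of consecutive indices. A \emph{splitting} of $B$ divides it into two blocks $B'<B''$. For $z\in\R^B$ let $\bar z'$ and $\bar z''$ be the means of $z$ over $B'$ and $B''$. For increasing $u\in\R^B$ put
\[
m_B(\xi,u)=1_{\{\xi\text{ is increasing on }B\}}\prod_{\text{splittings}}1_{\{\bar\xi''-\bar\xi'<\bar u''-\bar u'\}}.
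\]

\begin{lemma}\label{Sticky}
For each splitting let $\ell_*=(\bar u''-\bar u')/(\bar\xi''-\bar\xi')$. For $\ell>0$ and almost every $\xi$,
\[
m_B(\ell\xi,u)=\sum_{\text{splittings}}1_{\{\ell_*>\ell\}}\,m_{B'}(\ell_*\xi,u)\,m_{B''}(\ell_*\xi,u).
\]
\end{lemma}
\begin{proof}
The left side equals $1$ when $\xi$ is increasing and the smallest $\ell_*$ exceeds $\ell$. Consider the splitting after the index $l$, with $\ell_*>\ell$. Put $z=\ell_*\xi-u$ and $S_k=\sum_{j\le k}(z_j-\bar z)$, where $\bar z$ is the mean over $B$. Then $S_l=0$. For increasing $\xi$, this splitting is the unique minimizer exactly when $S_k>0$ at all other splitting points $k$. These are also the inequalities between means in $m_{B'}(\ell_*\xi,u)$ and $m_{B''}(\ell_*\xi,u)$. Finally, they imply $z_l\le\bar z\le z_{l+1}$ and hence $\xi_l<\xi_{l+1}$. So $\xi$ is increasing on $B$ as soon as it is increasing on $B'$ and $B''$.
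\end{proof}

A \emph{weight} on $B$ is a smooth function $\mathsf w$ of the gaps $u_{j+1}-u_j$ with compact support in $(1,2)^{|B|-1}$. Let $G_B(\ell)$ be the multiplier with symbol $\int m_B(\ell\xi,u)\mathsf w(u)\,du$, applied to $(f_j)_{j\in B}$. For $B=\{j\}$ this is a constant multiple of $f_j$. If $B=\{1,\dots,n\}$ and $\int\mathsf w=1$, then $G_B(\ell)\to C_n(f_1,\dots,f_n)$ as $\ell\to0$.

The differences $\bar u''-\bar u'$ form a system of linear coordinates on the space of gaps. Hence the symbol of $G_B(\ell)$ is the characteristic function of the simplex times a function of $\ell\xi$ with bounded derivatives. It vanishes unless all $|\xi_i-\xi_j|\lesssim1/\ell$.

\begin{definition}
A \emph{type} is a triple $(m,\beta,\varphi)$, where $1\le m\le n$, $0\le\beta\le2n+1$, and $\varphi$ is a bump function supported in a sufficiently short interval around $0$. The \emph{coefficient function} of $f$ is
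\[
F(x,\eta,\ell)=\int\hat f(\xi)\,\varphi\big(\ell(\xi/m-\eta)-\beta\big)e^{2\pi ix\xi}\,d\xi .
\]
We use the same formula when $f$ itself depends on $(x,\ell)$. The points $(x,\eta,\ell)$ are called \emph{tiles}.
\end{definition}

\begin{definition}
An \emph{elementary form} is
\[
\Lambda_{x,\ell}(f,g,h)=\ell\int F_1F_2\overline{F_3}(x,\eta,\ell)\,d\eta ,
\]
where $F_1,F_2,F_3$ are the coefficient functions of $f,g,h$ of types $(m_1,0,\varphi_1)$, $(m_2,\beta,\varphi_2)$, and $(m,\beta m_2/m,\varphi_3)$. Here $m=m_1+m_2$, $\beta\ge1/2$, and $\varphi_3=1$ on the convex hull of the supports of $\varphi_1$ and $\varphi_2$.
\end{definition}

\begin{prop}\label{Rec}
If $|B|\ge2$, then
\[
G_B(\ell)=\int_\ell^\infty\!\!\int_\R T(x,\ell')\,dx\,\frac{d\ell'}{\ell'},\qquad T=\sum_{\nu\ge1}c_\nu T_\nu ,
\]
where $c_\nu$ decreases rapidly and $\langle T_\nu(x,\ell),h\rangle=\Lambda_{x,\ell}(G_{B'}(\ell),G_{B''}(\ell),h)$. The splitting, the two weights, and the elementary form depend on $\nu$, with $m_1=|B'|$ and $m_2=|B''|$. All weights and bumps remain in bounded sets.
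\end{prop}
\begin{proof}
Integrate Lemma \ref{Sticky} against $\mathsf w$. For each splitting use as coordinates the gaps $u'$ in $B'$, the gaps $u''$ in $B''$, and $d=\bar u''-\bar u'\in(1,2n)$. The substitution $d=\ell'(\bar\xi''-\bar\xi')$ turns the corresponding term into
\[
\int_\ell^\infty\!\!\iint (d\,\mathsf w)\big(u',u'',\ell'(\bar\xi''-\bar\xi')\big)\,m_{B'}(\ell'\xi,u')\,m_{B''}(\ell'\xi,u'')\,du'\,du''\,\frac{d\ell'}{\ell'} .
\]
Choose a bump $\varphi$ and a lattice of numbers $\beta$ such that $\sum_\beta\int\varphi(z)\varphi(z+d-\beta)\,dz$ is a nonzero constant. Expand $(d\,\mathsf w)(u',u'',z_2-z_1+\beta)\varphi(z_1)\varphi(z_2)$ in a Fourier series, and multiply by cutoffs in each group of variables. This writes $d\,\mathsf w$ as a rapidly convergent sum of products $\mathsf w'(u')\mathsf w''(u'')\psi(d)$ with $\psi(d)=\int\varphi_1(z)\varphi_2(z+d-\beta)\,dz$. Part of the decay of the coefficients can be used to keep the factors in bounded sets. It remains to note that $\int\Lambda_{x,\ell}\,dx$ is the form of the bilinear multiplier $\psi(\ell(\xi_2/m_2-\xi_1/m_1))$.
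\end{proof}

Since the $f_j$ are Schwartz functions, these integrals converge absolutely in $C_0(\R)$.

\begin{lemma}\label{W}
There is a function $W$ with $\|W\|_2\lesssim\Delta^{O(1)}$ such that $\int|G_B(\ell)|^2\chi_{y,\ell}\lesssim W(y)$ and $|T(x,\ell)(y)|\lesssim W(y)\chi_{x,\ell}(y)$.
\end{lemma}
\begin{proof}
Let $W=M\big(\sum_j|f_j|^2+\sum_{m=2}^n\omega_\cdot(\R)^{2m/\varrho}\big)$. For $m=|B|\ge2$, cut $G_B(\ell)$ smoothly into frequency intervals of length $1/\ell$. By Lemma \ref{Smooth} the pieces are $\lesssim\omega_y(J)^{m/\varrho}$, where the intervals $J$ overlap boundedly. The pieces are almost orthogonal with respect to $\chi_{y,\ell}$ and $2m/\varrho\ge1$, so the first bound follows. Next,
\[
T_\nu(x,\ell)(y)=\ell^{-2}\int G_{B'}(\ell)(y+t/m_1)\,G_{B''}(\ell)(y-t/m_2)\,K\Big(\frac{y-x}\ell,\frac t\ell\Big)dt
\]
with $K$ a Schwartz function. The second bound follows by Cauchy--Schwarz.
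\end{proof}

\section{$C_n$ Estimates}
\subsection{Time-Frequency Definitions}
Let $\gamma=1/(100n)$. Fix $\Theta$ large in terms of $n$, and then a large power of two $A_0$. Tiles carry the measure $dx\,d\eta\,d\ell$.

\begin{definition}
The \emph{tent} with top interval $I$ and frequency $\xi$ is the set of tiles with $x\in I$, $\ell\le|I|$, and $\ell|\eta-\xi|\le\Theta$. Its \emph{length} is $|I|$. For a type with parameter $\beta$, the \emph{lacunary part} of the tent is given by $|\ell(\eta-\xi)+\beta|\ge\gamma$, and the \emph{core} by $|\ell(\eta-\xi)+\beta|\le\gamma/2$. We set
\[
\size(F)=\sup|F|+\sup_{\text{tents}}\Big(\frac1{|I|}\int_{\text{lacunary part}}|F|^2\Big)^{1/2}.
\]
\end{definition}

\begin{definition}
For an open set $\Omega$ let $\G(\Omega)=\{(x,\ell):[x-\ell,x+\ell]\not\subset\Omega\}$. A function $F$ is \emph{tame} on $\G$ if $\size(F1_\G)\lesssim\Delta^{O(1)}$ and if, for every $\lambda>0$, there are tents of total length $\lesssim\Delta^{O(1)}\lambda^{-5/2}$ outside of which $F1_\G$ has size at most $\lambda$.
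\end{definition}

The next lemma is standard. Part (a) is the weak $L^2$ case of \cite[Theorem 5.1]{DT}. Part (b) is the John--Nirenberg bound for sizes; see \cite[Lemma 6.13]{MS} and \cite{DPO}. The proofs use only orthogonality and Calder\'on--Zygmund theory, and they apply to $\ell^2$-valued functions.

\begin{lemma}\label{Emb}
Let $F$ be the coefficient function of $f\in L^2(\R;\ell^2)$.

(a) For each $\lambda>0$ there are tents of total length $\lesssim\lambda^{-2}\|f\|_2^2$ outside of which $F$ has size at most $\lambda$.

(b) For any set $\G$ of pairs $(x,\ell)$, $\size(F1_\G)\lesssim\sup_{(x,\ell)\in\G}\sup_{\ell'\ge\ell}\avg_{[x-\ell',x+\ell']}|f|$.
\end{lemma}

In particular, $F$ is tame on $\G(\Omega)$ if $\|f\|_2\le\Delta^{O(1)}$ and $Mf\le\Delta^{O(1)}$ off $\Omega$.

\begin{lemma}\label{Tri}
Let $F_1,F_2,F_3$ have the three types of an elementary form, in any order. If $F_1,F_2$ are tame on $\G$ and $F_3$ is the coefficient function of $h$, then
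\[
\int_\G|F_1F_2F_3|\lesssim\Delta^{O(1)}\size(F_11_\G)^{1/4}\|h\|_2,\qquad\int_\G|F_1F_2|^2\lesssim\Delta^{O(1)} .
\]
\end{lemma}
\begin{proof}
Normalize $\|h\|_2=1$, and let $s_i=\size(F_i1_\G)$. At each point of a tent at least two of the three types are lacunary. So the integral of $|F_1F_2F_3|$ over a tent is at most a constant times its length times the product of the sizes. For $z\in2^\Z$, remove tents of total length $\lesssim\Delta^{O(1)}z$ so that the sizes drop to $\min(s_1,z^{-2/5})$, $\min(s_2,z^{-2/5})$, and $z^{-1/2}$. The first integral is then
\[
\lesssim\Delta^{O(1)}\sum_z z^{1/2}\min(s_1,z^{-2/5})\min(s_2,z^{-2/5})\lesssim\Delta^{O(1)}s_1^{1/4}.
\]
The same argument bounds the second by $\Delta^{O(1)}\sum_{z\ge1}z^{-3/5}$.
\end{proof}

\subsection{Reduction to a Bilinear Estimate}
The localized bilinear version of Theorem \ref{MT} is

\begin{theorem}\label{BT}
Let $A\ge1$ and $\epsilon>0$. Suppose that $|f|,|g|\le\Delta^A$, that $|h|\le1$, that all three functions have $L^2$ norm at most $\Delta^A$, and that $Mg\le1$ off $\Omega$. Then for any elementary form, with $f,g,h$ inserted in any order,
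\[
\iint_{\G(\Omega)}|\Lambda_{x,\ell}|\,dx\,\frac{d\ell}\ell\lesssim\Delta^\epsilon\|f\|_1+\Delta^{-A}.
\]
\end{theorem}

We postpone its proof to \S5 and devote the rest of \S4 to

\begin{prop}\label{Red}
Theorem \ref{BT} implies Theorem \ref{MT}.
\end{prop}

Let $\delta_B=\prod_{j\in B}\min(1,|E_j|)$. Put $X_B=L^1$ and $X_B^*=L^\infty$ if $|E_j|\le1$ for some $j\in B$. Otherwise put $X_B=L^\infty$ and $X_B^*=L^1$.

\begin{definition}\label{Res}
A block $B$ is \emph{resolved} if for all $\epsilon>0$, $C\ge1$, each weight, and each type with $m=|B|$, there is a small open set $\Omega$ such that for $(x,\ell)\in\G(\Omega)$
\[
G_B(\ell)=\E_\sigma\big[a_\sigma(x,\ell)\Gamma_\sigma\big]+\mathsf R(x,\ell),\qquad|a_\sigma|\le1,\quad|\Gamma_\sigma|\le S .
\]
Here $\sigma$ is a random parameter, and the functions $\Gamma_\sigma$ do not depend on $(x,\ell)$. We require that $\|S\|_2$ and $\|S\|_\infty$ be polynomial and that $\|S\|_{X_B}\lesssim\Delta^\epsilon\delta_B$. We also require that the coefficient functions of $G_B$ and $\mathsf R$ be tame on $\G(\Omega)$, and that the latter have size $\lesssim\Delta^{-C}$ there.
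\end{definition}

We shall show by induction that every block is resolved, uniformly over bounded sets of weights and bumps. Singletons are resolved by Lemma \ref{Emb}. From now on, $|B|\ge2$ and all proper sub-blocks of $B$ are resolved.

\begin{lemma}\label{Node}
For all $\epsilon,C$ there is a small open set $\Omega$ with the following properties. Write $\G=\G(\Omega)$.

(a) If $|a|\le1$, then $\Gamma^a=\iint_\G aT\,dx\,d\ell/\ell$ has $L^2$ norm $\lesssim\Delta^{O(1)}$. Its norm in the lattice $X_B+\Delta^{-C}L^1+\Delta^{-C}L^2$ is $\lesssim\Delta^\epsilon\delta_B$.

(b) $T^\G(\ell)=\int_{(x,\ell)\in\G}T(x,\ell)\,dx$ satisfies $\int\|T^\G(\ell)\|_2^2\,d\ell/\ell\lesssim\Delta^{O(1)}$.

(c) The two coefficient functions in $T_\nu$ are tame on $\G$, up to a fixed power of $\nu$.
\end{lemma}
\begin{proof}
Consider first a single $T_\nu$. Apply Definition \ref{Res} to $B'$ and $B''$ with parameters $\epsilon/10$ and a large $C_1$. Lemma \ref{Tri} gives the $L^2$ bound in (a), and together with Plancherel's theorem it gives (b). By duality it remains to show that
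\[
\iint_\G|\Lambda_{x,\ell}(G_{B'}(\ell),G_{B''}(\ell),h)|\,dx\,\frac{d\ell}\ell\lesssim\Delta^\epsilon\delta_B
\quad\text{if }\|h\|_{X_B^*}\le1,\ \ \|h\|_2,\|h\|_\infty\le\Delta^C .
\]
By Lemma \ref{Tri}, the terms containing a remainder $\mathsf R$ contribute $\Delta^{O(1)+C-C_1/4}\le\delta_B$. We are left with an average of forms $\Lambda(\Gamma',\Gamma'',h)$, where $|\Gamma'|\le S'$ and $|\Gamma''|\le S''$.

If $X_{B'}=L^1$, enlarge $\Omega$ so that $MS''\lesssim\Delta^{\epsilon/5}\delta_{B''}$ off $\Omega$. Then apply Theorem \ref{BT} to suitable multiples of $\Gamma',\Gamma'',h$, in this order. The case $X_{B''}=L^1$ is symmetric. If $X_B=L^\infty$, apply it to multiples of $h,\Gamma',\Gamma''$.

The exceptional set obtained has measure $\lesssim\Delta^{-\epsilon'}$. To sum in $\nu$, use this result with $\nu^{2/\epsilon'}\Delta$ in place of $\Delta$. The union of the exceptional sets is small, and $c_\nu$ absorbs the powers of $\nu$.
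\end{proof}

Call a family \emph{simple} if it has the form $\Gamma^{a_{i(x,\ell)}}$, where the $a_i$ are bounded by $1$ and have disjoint supports.

\begin{lemma}\label{Simple}
After $\Omega$ is enlarged by a small set, a simple family has a decomposition as in Definition \ref{Res}, with parameters $2\epsilon$ and $C-3$.
\end{lemma}
\begin{proof}
Let $S=(\sum_i|\Gamma^{a_i}|^2)^{1/2}$. By Khintchine's inequality, $S$ obeys both bounds in Lemma \ref{Node}(a). The family is therefore tame off a small set, by Lemma \ref{Emb}. Write $S=S_1+S_2$ with $S_1,S_2\ge0$, where $S_1$ is polynomially bounded, $\|S_1\|_{X_B}\lesssim\Delta^\epsilon\delta_B$, and $\|S_2\|_{L^1+L^2}\lesssim\Delta^{1-C}$. The part of $S_1$ above a large power of $\Delta$ has been moved into $S_2$. Split the vector $(\Gamma^{a_i})_i$ in the same proportions. Off a small set $MS_2\le\Delta^{3-C}$, so the second part is an admissible remainder by Lemma \ref{Emb}.

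Let $(\Gamma_i)$ be the first part, and let $\sigma_i$ be independent random signs. Let $\Gamma_\sigma$ equal $\sum\sigma_i\Gamma_i$ where this sum is at most $S_1\log\Delta$ in modulus, and $0$ elsewhere. By Bessel's inequality and the subgaussian tail bound, $(\Gamma_i-\E\sigma_i\Gamma_\sigma)_i$ has $\ell^2$ norm $\lesssim e^{-c\log^2\Delta}S_1$. It is again an admissible remainder.
\end{proof}

\subsection{Size Estimates}
\begin{lemma}\label{Far}
Let $F$ be the coefficient function of $\ell\mapsto G_B(A_0\ell)$. For $\lambda>0$, the set $\{|F|>\lambda\}$ is covered by the cores of tents of total length $\lesssim\Delta^{O(1)}\lambda^{-11/10}$. On $\G(\Omega)$, for a suitable small $\Omega$, the function $F$ is tame and
\[
\size(F1_{\{|F|\le\lambda\}})\lesssim\Delta^{O(1)}\lambda^{9/20}\qquad(0<\lambda<1).
\]
The set where the coefficient function of $G_B(\ell)$ exceeds $\lambda$ is also covered by tents of total length $\lesssim\Delta^{O(1)}\lambda^{-11/10}$.
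\end{lemma}
\begin{proof}
Put $\omega'_y(J)=\omega_y(J)\omega_y(\R)^{(m-2)/2}$, so that $\int\omega'_y(\R)\,dy\lesssim\Delta$. Since $A_0$ is large, Lemma \ref{Smooth} gives
\[
|F(y,\eta,\ell)|^{11/10}\lesssim\omega'_y(J),\qquad J=\eta+\ell^{-1}[\beta-\gamma/100,\ \beta+\gamma/100].
\]
As $F$ is band-limited in $y$, we also have $|F(x,\eta,\ell)|^{11/10}\lesssim\int\omega'_y(J)\chi_{x,\ell}(y)\,dy$.

Thus $|F(x,\eta,\ell)|>\lambda$ implies that, for some $k\in\Z$, the average of $\omega'_y(J)$ over $I=x+[k\ell,(k+1)\ell]$ is $\gtrsim\lambda^{11/10}(1+|k|)^{10}$. For each $k$ select disjoint rectangles $I\times J$ by Vitali's procedure, beginning with the longest $I$. By superadditivity, their lengths sum to $\lesssim\Delta\lambda^{-11/10}(1+|k|)^{-10}$. Take the tents whose tops are the $O(1+|k|)$-fold dilates of the selected $I$ and whose frequencies are the centers of the selected $J$. Their cores cover $\{|F|>\lambda\}$. For $G_B(\ell)$ the intervals $J$ have length $O(1/\ell)$, and the same argument works because $\Theta$ is large.

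Let $\Omega=\{M\omega'_\cdot(\R)>\Delta^2\}$. On the lacunary part of a tent with top $I$, the intervals $J$ lie in dyadic annuli around $\xi$. So the integral of $|F|^{11/10}$ over it is $\lesssim\int_I\omega'_y(\R)\,dy$, which is $\lesssim\Delta^2|I|$ if the tent meets $\G(\Omega)$. This gives the size bounds. Tameness follows since $\frac{11}{10}\cdot\frac{20}9<\frac52$.
\end{proof}

\subsection{Decomposition of the Truncations}
\begin{prop}\label{Step}
The block $B$ is resolved.
\end{prop}
\begin{proof}
Fix $\epsilon$, $C$, and a type, and let $C_1$ be large. Take $\Omega$ and $\G$ from Lemma \ref{Node} with parameters $\epsilon/4$ and $C_1$. We enlarge $\Omega$ finitely many times to a small set $\Omega'$ and write $\G'=\G(\Omega')$. For $(x,\ell)\in\G'$, let $x_0$ denote a point of $[x-\ell,x+\ell]\setminus\Omega'$. Whenever a function $u$ has been constructed, we may assume that $Mu(x_0)\le\Delta\min(\|u\|_1,\|u\|_2)$.

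By Lemma \ref{Simple}, it suffices to write $G_B(\ell)$ as a sum of $O(\log\Delta)$ simple families and a tame remainder of size $\lesssim\Delta^{-C}$.

\smallskip
\emph{Step 1: the complement of $\G$.} Say $|\Omega|\lesssim D^{-2}$ with $D=\Delta^{\epsilon'}$, and include $\{M1_\Omega>1/D\}$ in $\Omega'$. If $(x',\ell')\notin\G$ and $x_0\notin\Omega'$, then $|x'-x_0|\gtrsim\max(D\ell',\dist(x',\Omega^c))$. Hence
\begin{equation}\label{Z}
Z(y)=\iint_{\G^c}\chi_{x',\ell'}(y)\,dx'\frac{d\ell'}{\ell'}\quad\text{satisfies}\quad\int_{\R\setminus\Omega'}Z\lesssim D^{3-N}|\Omega| .
\end{equation}
So we may assume that $Z(x_0)$ is smaller than any prescribed power of $1/\Delta$.

\smallskip
\emph{Step 2: nearby scales.} We have
\[
G_B(\ell)-G_B(A_0\ell)=\int_\ell^{A_0\ell}T^\G(\ell')\,\frac{d\ell'}{\ell'}+E_1(\ell),
\]
where $E_1$ comes from $\G^c$. In the variable $\log_2\ell'$, round the limits of integration to multiples of $2^{-J}\approx\Delta^{-C_1}$. The rounded range is a union of dyadic intervals, with $O(1)$ of each length between $2^{-J}$ and $1$. This gives $O(\log\Delta)$ simple families and a rounding error $E_2$.

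The coefficient function $F$ of $E_1+E_2$ satisfies
\[
|F|^2+\ell\int|F|^2\,d\eta\lesssim e(x,\ell):=\int|E_1(\ell)+E_2(\ell)|^2\chi_{x,\ell}.
\]
For $E_2$ we use $|E_2|\lesssim2^{-J}W$ and $\int|E_2(\ell)|^2\,d\ell/\ell\lesssim2^{-J}\int|T^\G(\ell)|^2\,d\ell/\ell$, together with Lemma \ref{Node}(b). By Lemma \ref{W}, the contribution of $E_1$ to $e$ on $\G'$ is $\lesssim\Delta^{O(1)}z(x,\ell)$, where $z(x,\ell)$ is the part of the integral $Z(x)$ with $\ell\le\ell'\le A_0\ell$. For fixed $x$, both $\sup z$ and $\int z\,d\ell/\ell$ over $\G'$ are $\lesssim\sup Z(x_0)$. Also $\iint_{\G'}z\,dx\,d\ell/\ell\lesssim|\Omega|$. Therefore
\[
\size(F1_{\G'})\lesssim\Delta^{O(1)-C_1/2},\qquad\int_{\G'}|F|^2\lesssim\Delta^{O(1)} .
\]

We check that $F$ is tame. Successively remove tents of nearly maximal length on whose lacunary part the remaining integral of $|F|^2$ exceeds $\lambda^2|I|$. Their total length is $\lesssim\Delta^{O(1)}\lambda^{-2}$. The set $\{|F|>\lambda\}$ is covered by tents by Lemmas \ref{Far} and \ref{Emb}, since $E_1+E_2$ is $G_B(\ell)-G_B(A_0\ell)$ minus simple families.

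\smallskip
\emph{Step 3: heavy tents.} Let $\kappa=\Delta^{-C_1}$. For each $\nu\le1/\kappa$, choose tents outside of which the first coefficient function in $T_\nu$ has size at most $\kappa$ on $\G$. Add the tents given by Lemma \ref{Far} for $\lambda=\kappa$. Call the resulting family $\mathbb T$, and let $\mu\ge1$ be a polynomial bound for its total length.

Each $T_\nu(x,\ell)$ is an integral of wave packets in $\eta$. Write $T=T^{\rm in}+T^{\rm out}$, where $T^{\rm in}$ collects the terms with $\nu\le1/\kappa$ and tile in $\bigcup\mathbb T$. By Lemma \ref{Tri},
\begin{equation}\label{out}
\Big\|\iint_\G aT^{\rm out}\,dx\,\frac{d\ell}\ell\Big\|_2\lesssim\Delta^{O(1)}\kappa^{1/4}\qquad(|a|\le1).
\end{equation}

\smallskip
\emph{Step 4: stopping graphs.} Put $\zeta=\kappa^2/\mu$, $L=\zeta^{-2}$, and $H=D^{1/2}$, and assume $Z(x_0)\le1/L$. For $\lambda:\R\to[0,\infty]$ let
\[
\Gamma_\lambda=\iint_{\G\cap\{\ell'>A_0\lambda(x')\}}T(x',\ell')\,dx'\frac{d\ell'}{\ell'} .
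\]
Start with $\lambda_0=\infty$. Given $\lambda_g$, call a pair $(x,\ell)\in\G'$ with $\ell\le\lambda_g(x)$ \emph{bad} if
\[
\frac1\ell\int_{|y-x|\le H\ell}|G_B(A_0\ell)-\Gamma_{\lambda_g}|\,dy\ge\zeta .
\]
Define $\lambda_{g+1}(y)$ as the supremum of $(\ell-|x-y|/L)_+$ over bad pairs. The bad pairs form a bounded set which is closed in $\{\ell>0\}$. So $\lambda=\lambda_{g+1}$ is compactly supported and $1/L$-Lipschitz, and $\lambda\le\lambda_g$. We claim that
\begin{equation}\label{pack}
|\{\lambda_{g+1}>0\}|\lesssim(L/\zeta)^2\|\Gamma_{\lambda_{g+1}}-\Gamma_{\lambda_g}\|_2^2 .
\end{equation}

Let $\lambda(y_0)>0$, and let $(x,\ell)$ attain the supremum. Then $|x-y_0|\le L\ell$, and the Lipschitz bound forces $\lambda(x)=\ell$. Let $Z_\lambda(y)$ be the integral of $\chi_{x',\ell'}(y)\,dx'\,d\ell'/\ell'$ over the region $\ell'<A_0\lambda(x')$, $|x'-y|\ge L\lambda(x')/8$. Then $\|Z_\lambda\|_1\lesssim L^{1-N}|\{\lambda>0\}|$. By Lemma \ref{W}, for $|y-x|\le H\ell$,
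\[
|G_B(A_0\ell)(y)-\Gamma_\lambda(y)|\lesssim W(y)\Big(Z(x_0)+\frac HL+\inf_{[x-\ell,x+\ell]}Z_\lambda\Big).
\]
The first term accounts for $\G^c$. The others account for the pairs $(x',\ell')$ with $\ell'$ between $A_0\ell$ and $A_0\lambda(x')$. Among these, the last term covers those with $\lambda(x')>\ell$ and $|x'-x|\ge L\ell/2$.

Since $(x,\ell)$ is bad, either $M(\Gamma_\lambda-\Gamma_{\lambda_g})(y_0)\gtrsim\zeta/L$ or $MZ_\lambda(y_0)\gtrsim\Delta^{-O(1)}\zeta/L$. By the weak type $(1,1)$ inequality, the second alternative holds on at most half of $\{\lambda>0\}$. This proves \eqref{pack}.

By Lemma \ref{Node}(a) and random signs, $\sum_g\|\Gamma_{\lambda_{g+1}}-\Gamma_{\lambda_g}\|_2^2\lesssim\Delta^{O(1)}$. The sets $\{\lambda_g>0\}$ decrease, so $\{\lambda_K>0\}$ is small for some $K\le\Delta^{O(1)}(L/\zeta)^2$. Add it to $\Omega'$. Each $(x,\ell)\in\G'$ now satisfies $\lambda_{g+1}(x)<\ell\le\lambda_g(x)$ for a unique $g=g(x,\ell)<K$, and it is not bad at that stage. The binary expansion of $g$ writes $\Gamma_{\lambda_{g(x,\ell)}}$ as a sum of $O(\log\Delta)$ simple families.

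\smallskip
\emph{Step 5: the remainder.} Let $F$ now be the coefficient function of $G_B(A_0\ell)-\Gamma_{\lambda_{g(x,\ell)}}$. It is tame, and we must bound its size on $\G'$. First, $|F|\lesssim\zeta$. This holds because $(x,\ell)$ is not bad, and because the region $|y-x|>H\ell$ contributes a polynomial quantity times an arbitrarily high power of $1/H$. Put
\[
V(x,\eta,\ell)=\sum_{(I,\xi)\in\mathbb T}1_{\{\ell\le|I|,\ |\ell(\eta-\xi)+\beta|\le\gamma/2\}}\Big(1+\frac{\dist(x,I)}{|I|}\Big)^{-10}.
\]
The frequency condition in one summand is compatible with the lacunary part of a given tent only for a bounded range of $\log\ell$. So $\size(V^{1/2}1_{\G'})^2$ is controlled by the maximal function of $\sum_{\mathbb T}(1+\dist(\cdot,I)/|I|)^{-10}$, and it is $\lesssim\Delta\mu$.

Where $V\ge2^{-10}$, we have $|F|\lesssim(\zeta V)^{1/2}$. On the other tiles, $F$ is a sum of four terms.
\begin{enumerate}
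\item The coefficient function of $G_B(A_0\ell)$. It has size $\lesssim\Delta^{O(1)}\kappa^{9/20}$ there, by Lemma \ref{Far}.
\item The contribution of $T^{\rm out}$ to $\Gamma_{\lambda_g}$. It has size $\lesssim\Delta^{O(1)}\kappa^{1/4}$, by \eqref{out}, the binary expansion of $g$, and Lemma \ref{Emb}(b).
\item The contribution of $T^{\rm in}(x',\ell')$ with $\ell'\ge A_0\ell/2$. As $A_0$ is large, a tent $(I,\xi)$ contributes only if the indicator in its summand of $V$ is nonzero. Then $\dist(x,I)\ge|I|$, so the tails of the wave packets can be summed absolutely. This term is $\lesssim\Delta^{O(1)}V$.
\item The contribution of $T^{\rm in}(x',\ell')$ with $\ell'<A_0\ell/2$. Here $\lambda_g(x')<\lambda_g(x)/2$, so $|x'-x|\ge L\lambda_g(x)/2$. Consider the tiles whose output frequencies meet those of $(x,\eta,\ell)$ and for which $x'$ lies in a given interval of length $\ell$. Apart from a bounded range of scales, they lie in one tent and are lacunary for both inputs. The integral of $|F_1F_2|$ over them is thus $\lesssim\Delta^{O(1)}\ell$. So this term is $\lesssim\Delta^{O(1)}(\ell/(L\lambda_g(x)))^{10}$, and it has size $\lesssim\Delta^{O(1)}K^{1/2}L^{-10}$.
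\end{enumerate}
Since $\min(\zeta,\Delta^{O(1)}V)\le\Delta^{O(1)}(\zeta V)^{1/2}$ and $\zeta\mu=\kappa^2$, we obtain $\size(F1_{\G'})\lesssim\Delta^{O(1)}\kappa^{1/4}$. This is $\lesssim\Delta^{-C}$ for large $C_1$.
\end{proof}

\subsection{Synthesis}
\begin{proof}[Proof of Proposition \ref{Red}]
Let $E_0$ have finite positive measure. By dilation we may assume $|E_0|=1$. Let $\Delta$ be a large constant times $\max_j\max(|E_j|,|E_j|^{-1})$. Apply Lemma \ref{Node} and \eqref{Z} to $B=\{1,\dots,n\}$, with $\int\mathsf w=1$. Off a set $\Omega'$ of measure at most $1/2$ we have
\[
C_n(f_1,\dots,f_n)=\Gamma^1+O(WZ),\qquad Z\le\Delta^{-C}.
\]
Hence, for $|h|\le1_{E_0\setminus\Omega'}$ and small $\epsilon$,
\[
|\langle C_n(f_1,\dots,f_n),h\rangle|\lesssim\Delta^\epsilon\prod_j\min(1,|E_j|)\lesssim\prod_j|E_j|^{1/p_j}.
\]
This is the restricted weak type form of \eqref{main}. It extends to all measurable $|f_j|\le1_{E_j}$ by approximation, since $C_n$ is bounded for $p_j=\varrho$ by Theorem \ref{Var}. The set of exponents is open, so multilinear Marcinkiewicz interpolation \cite[Chapter 3]{Th} gives \eqref{main}.
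\end{proof}

\section{Bilinear Estimates near $L^1\times L^1\times L^\infty$}
In this section we prove Theorem \ref{BT}.

\subsection{Reduction to a Gaussian Model}
For $p\in\R^3$ and $\ell>0$, let $\mu_j$ be the Gaussian probability measure with mean $p_j$ and variance $\ell^2$, and let $\psi_j(v)=(v-p_j)/\ell$. For bounded kernels $F,G,H$ set
\[
\mathcal T(F,G,H;p,\ell)=\int F(v_0,v_1)G(v_1,v_2)H(v_2,v_0)\prod_{j=0}^2\psi_j(v_j)\,d\mu_j(v_j).
\]
Given $a,b$ with $ab(a+b)\neq0$, we associate to $f,g,h$ the kernels
\[
f\Big(\frac{v_1-v_0}a\Big),\qquad g\Big(\frac{v_2-v_1}b\Big),\qquad h\Big(\frac{v_2-v_0}{a+b}\Big),
\]
and we write $p(u,x)=(u,\ u+ax,\ u+(a+b)x)$.

Take $a=m_1$ and $b=m_2$, and let $m_1\xi_1,m_2\xi_2,m\xi_3$ be the three frequencies in an elementary form. Its symbol is $e^{2\pi ix(m_1\xi_1+m_2\xi_2-m\xi_3)}$ times a smooth compactly supported function of $\ell(\xi_3-\xi_1,\xi_1-\xi_2,\xi_2-\xi_3)$. None of these three coordinates vanishes on the support. Extend this function to $\R^3$ with the same properties, and divide it by the Fourier transform of $\prod_jv_je^{-v_j^2/2}$. This gives a Schwartz function $c$ such that, for every $u$,
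\[
\Lambda_{x,\ell}(f,g,\bar h)=\int_{\R^3}c(\tau)\,\mathcal T(f,g,h;p(u,x)+\ell\tau,\ell)\,d\tau .
\]
Relabeling the $v_j$ permutes the functions and changes $a,b$. We may therefore assume that $f,g,h$ appear in this order.

Let $L=\Delta^\epsilon$. Fix a smooth partition of unity $\sum_k\beta_k(\ell)=1$, where $\beta_k(\ell)=\beta_0(2^k\ell)$ is supported in $\{2^{-k-1}\le L\ell\le2^{-k+1}\}$. Choose $k(\ell)$ with $\beta_{k(\ell)}(\ell)\ge1/2$. The pair $(x,\ell)$ \emph{belongs} to the dyadic interval $I$ if $|I|=2^{-k(\ell)}$ and $x$ lies in the middle half of $I$. Put
\[
\Lambda_I=\iint_{(x,\ell)\text{ belongs to }I}\int_0^1\!\!\int_{|\tau|\le L^{1/10}}|\mathcal T(F,G,H;p(u,x)+\ell\tau,\ell)|\,d\tau\,du\,dx\,\frac{d\ell}\ell .
\]

\begin{prop}\label{Dy}
Let $|f|,|g|\le\Delta$ and $|h|\le1$. Let $\D$ be a finite family of dyadic intervals with largest element $I_0$, on each of which $|f|$ and $|g|$ have average at most $1$. Then $\sum_{I\in\D}\Lambda_I(f,g,h)\lesssim\Delta^{O(\epsilon)}|I_0|$.
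\end{prop}

\begin{proof}[Proof that Proposition \ref{Dy} implies Theorem \ref{BT}]
Let $C$ be large in terms of $A$. By Lemmas \ref{Emb} and \ref{Tri}, the pairs $(x,\ell)$ for which $\avg_{[x-\ell',x+\ell']}|f|\le\Delta^{-C}$ for all $\ell'\ge\ell$ contribute $O(\Delta^{-A})$. We discard them.

By monotone convergence we may keep finitely many scales and bounded $x$. After a random translation of the grid, each remaining pair belongs to a dyadic interval $I$ with probability $1/2$. On such an interval $\avg_I|g|\lesssim1$ and $Mf\gtrsim\Delta^{-C}/L$.

Sort these intervals by the dyadic size $\lambda$ of $\max(\avg_I|f|,\Delta^{-C})$. There are $O(\log\Delta)$ classes, and the maximal intervals of each class have total length $\lesssim L\|f\|_1/\lambda$. Apply Proposition \ref{Dy} to $f/\lambda$, with a power of $\Delta$ in place of $\Delta$ and with $\epsilon$ correspondingly small. This treats the range $|\tau|\le L^{1/10}$. For larger $|\tau|\approx2^k$, increase $\Delta$ until $L^{1/10}\approx2^k$. The loss is $2^{O(k)}$, which the decay of $c$ absorbs.
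\end{proof}

We turn to Proposition \ref{Dy}. We may assume $I_0=[0,1]$ and work only with intervals above a fixed smallest length. It is enough to bound the sum of $\Lambda_I$ over all dyadic $I\subset I_0$ which are not contained in certain \emph{exceptional} intervals of total length at most $1/2$. The argument can then be repeated on the maximal remaining members of $\D$.

\subsection{Energy Estimates}
Fix $3<q<4$ so close to $4$ that $\frac1q=\frac{1-\vartheta}4+\frac\vartheta2$ with $\vartheta\le\epsilon$. Let $\tilde\mu_j$ be the Gaussian measure with mean $p_j$ and variance $2\ell^2$. In this section, $\|\cdot\|_q$ applied to a kernel denotes its Schatten norm as an operator between the spaces $L^2(\tilde\mu_j)$. Put $s=\ell^2$ and
\[
\nu(p)=bp_0-(a+b)p_1+ap_2=\sum c_jp_j ,
\]
so that $\nu$ vanishes on the points $p(u,x)$. Let $\mathcal N(p,s)$ be the centered Gaussian density of variance $\Xi s$, evaluated at $\nu(p)$, where $\Xi=L^{1/5}$.

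\begin{lemma}\label{Bell}
There are functionals $\mathcal B_j(F,G,H;p,s)$ and constant coefficient operators $\mathcal L_j$, $j=0,1,2$, of first order in $s$ and second order in $p$, with coefficients $O(L)$, such that $\mathcal L_j^*\mathcal N=0$ and:

(a) $\mathcal L_j\mathcal B_j\ge0$ and $|\mathcal T|\lesssim s\sum_j\mathcal L_j\mathcal B_j$.

(b) If $\|F\|_q,\|G\|_q,\|H\|_2\le1$, then $0\le\mathcal B_j\lesssim L$, and replacing $F$ by $0$ changes $\mathcal B_j$ by $O(L\|F\|_q^2)$. The same holds for $G$. In general $\mathcal B_j/L$ grows at most polynomially in these norms.
\end{lemma}
\begin{proof}
For $z\in2^\Z$ set $\lambda_F=\lambda_G=z^{-1/q}$ and $\lambda_H=z^{-1/2}$. Let $\phi(t)=t/(1+t)$ and $\Psi(t)=t-\log(1+t)$, so that $\Psi'=\phi$. We describe the construction at the vertex $0$; the other two are the same.

Let $R_1=\lambda_F^{-2}FF^*$ and $R_2=\lambda_H^{-2}H^*H$. These act on $L^2(\mu_0)$, and $v_1,v_2$ are integrated against $\tilde\mu_1,\tilde\mu_2$. Put
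\[
R=R_1+R_2,\qquad P=\phi(R),\qquad U=\tr\Psi(R),\qquad U_i=\tr\Psi(R_i).
\]
Let $D_j=c_j^{-1}\partial_{p_j}$. Let $\mathcal H_j(U)$ be the second derivative of $U$ with respect to the $j$th measure, in the direction obtained by applying $D_j$ to that measure. By the heat equation there are constants $k_j>0$ with
\[
-2\partial_sU+\sum_jk_jD_j^2U=\sum_jk_j\mathcal H_j(U).
\]
The operator $R$ is linear in $(\tilde\mu_1,\tilde\mu_2)$, and it has the same nonzero spectrum as an operator which is linear in $\mu_0$. Differentiating $\log\det(1+R)$ and writing $Q=(1+R)^{-1}$, we find
\begin{gather*}
\mathcal H_0(U)=\frac{\tr(P\psi_0P\psi_0)}{c_0^2s},\qquad
\mathcal H_i(U)=\tr\big[(Q\,D_iR_i)^2\big]\quad(i=1,2),\\
D_1D_2U=\tr\big[Q\,(D_1R_1)\,Q\,(D_2R_2)\big].
\end{gather*}
All $\mathcal H_j$ are nonnegative, for $U_1$ and $U_2$ as well. Since $Q\le(1+R_i)^{-1}$, Cauchy--Schwarz gives
\[
2|D_1D_2U|\le\mathcal H_1(U)+\mathcal H_2(U)\le\mathcal H_1(U_1)+\mathcal H_2(U_2).
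\]
Define
\[
\mathcal L_0=-2\partial_s+\sum_jk_jD_j^2-\Big(\Xi+\sum_jk_j\Big)D_1D_2,\qquad\mathcal B_{0,z}=U+C\Xi(U_1+U_2).
\]
Then $\mathcal L_0^*\mathcal N=0$, because $D_j\nu=1$ for each $j$. Since $D_1D_2U_i=0$, for large $C$ we get
\[
\mathcal L_0\mathcal B_{0,z}\gtrsim s^{-1}\tr(P\psi_0P\psi_0).
\]
Set $\mathcal B_j=\sum_zz^{-2/q-1/2}\mathcal B_{j,z}$. Differentiation and integration by parts are understood termwise in $z$.

To prove (a), let $m_j=d\mu_j/d\tilde\mu_j$. Both $m_j$ and $m_j\psi_j$ are bounded, and on the spaces $L^2(\tilde\mu_j)$
\[
\mathcal T=\tr(m_0\psi_0F\,m_1\psi_1G\,m_2\psi_2H).
\]
Split $F=\sum_zF_z$, where $F_z$ carries the singular values in $(\lambda_F(2z),\lambda_F(z)]$, and likewise for $G$ and $H$. Group the terms by the smallest of the three indices. A typical group contains $F_{\ge z}$, $G_{\ge z}$, and $H_z$. Let $\Pi_0,\Pi_2$ be the projections onto the singular vectors of $H_z$. The group is then
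\[
\lesssim\lambda_H\,\|\Pi_0m_0\psi_0F_{\ge z}\|_2\,\|G_{\ge z}m_2\psi_2\Pi_2\|_2 .
\]
Let $\tilde R$ be the analogue of $R$ on $L^2(\tilde\mu_0)$. As $\phi$ is operator monotone, both $\Pi_0$ and $\lambda_F^{-2}F_{\ge z}F_{\ge z}^*$ are $\lesssim\phi(\tilde R)$. Hansen's inequality \cite{Han} says that $X^*\phi(\tilde R)X\le\phi(X^*\tilde RX)$ for contractions $X$. It gives $m_0^{1/2}\phi(\tilde R)m_0^{1/2}\lesssim P$, under the natural identification of the two $L^2$ spaces. Hence
\[
\|\Pi_0m_0\psi_0F_{\ge z}\|_2^2\lesssim\lambda_F^2\tr(P\psi_0P\psi_0),
\]
and similarly at the vertex $2$. Since $\lambda_F\lambda_G\lambda_H=z^{-2/q-1/2}$, this proves (a).

For (b), note that $\Psi(t)\lesssim\min(t,t^{q/2},t^2)$, and that $\tr\Psi(R_1+R_2)\lesssim U_1+U_2$ by convexity. Thus $U\lesssim\min(z,z^{4/q})$, which is summable against $z^{-2/q-1/2}$ because $q<4$. By convexity again, replacing $F$ by $0$ changes $U$ by at most $\tr(PR_1)$. We have $\tr P^2\lesssim U$. Apply H\"older's inequality with $R_1$ in the Schatten class $q/2$ if $z\ge1$, and in the class $2$ if $z<1$. This gives $\tr(PR_1)\lesssim\min(z,z^{4/q})\|F\|_q^2$. The terms $U_i$ and the other vertices are treated in the same way.
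\end{proof}

The Schatten norms will be controlled by the following lemma.

\begin{lemma}\label{C4}
Let $E$ be a kernel on a product of two probability spaces. Suppose that $|E|\le\Delta$ and that $\int_{A\times A'}|E|\lesssim L(|A|+\rho)(|A'|+\rho)$ for all $A,A'$. Then $\|E\|_q^2\lesssim L^2(\int|E|+\Delta\rho)$.
\end{lemma}
\begin{proof}
By the layer cake formula, $\langle|E|u,u'\rangle\lesssim L(\int u+\Delta\rho)(\int u'+\Delta\rho)$ whenever $0\le u,u'\lesssim\Delta$. Let $r$ and $r'$ be the row and column integrals of $|E|$. Using this bound twice,
\begin{align*}
\|E\|_4^4&\le\int|E(v,w)|\Big(\iint|E(v',w)||E(v',w')||E(v,w')|\,dv'dw'\Big)dv\,dw\\
&\lesssim L\int|E(v,w)|(r(v)+\Delta\rho)(r'(w)+\Delta\rho)\lesssim L^2\Big(\int|E|+\Delta\rho\Big)^2.
\end{align*}
Now interpolate with $\|E\|_2^2\le\Delta\int|E|$.
\end{proof}

\subsection{Decomposition into Spread Pieces}
Let $I$ be dyadic, and let $A,A'$ be $|I|$-periodic sets of densities $\alpha,\alpha'$. With $t$ uniform in $[0,1]$, define $k$ by
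\[
k\Big(\frac{v_1-v_0}a\Big)=\E_t\,1_{A+t}(v_0)1_{A'+t}(v_1).
\]
Note that $\avg_Ik\lesssim\alpha\alpha'$. For $g$ we use $b$ in place of $a$.

\begin{definition}
A function $u\ge0$ is \emph{$(\tau,\rho)$-spread} on $I$ if $\avg_I(uk)\le\tau(\alpha+\rho)(\alpha'+\rho)$ for all such $A,A'$.
\end{definition}

If $u$ is $(L,\rho)$-spread on $I$, then periodization shows that the kernel of $u1_I$ satisfies the rectangle condition of Lemma \ref{C4} on any square of side comparable to $|I|$.

\subsubsection{Atoms}
Fix $\rho$ with $1/\rho$ polynomial. Each point of $I_0$ will carry a \emph{level} $\tau\in\{1,L,L^2,\dots\}$ and an \emph{atom} $\fa=(I_\fa,A_\fa,A'_\fa,\pi_\fa)$. Initially the level is $1$ and the atom is $(I_0,\R,\R,1)$.

Run through the dyadic intervals $I$ from large to small. For each $I$, run through the levels $\tau$ in increasing order. Let $P\subset I$ be the set of points of level $\tau$. As long as $|f|1_P$ is not $(L\tau,\rho)$-spread on $I$, choose a violating pair $A,A'$. The values $k\le\rho^2/(2\Delta)$ account for at most half of the violation. So there is a dyadic number $y$ such that $P'=P\cap\{y<k\le2y\}$ satisfies
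\[
y\int_{P'}|f|\gtrsim\frac{L\tau(\alpha+\rho)(\alpha'+\rho)|I|}{\log\Delta}.
\]
Give the points of $P'$ the level $L\tau$ and the atom $(I,A,A',L\tau/y)$.

Each step moves a definite amount of mass, so the process stops. There is no violation once $\tau\gg\Delta$, so the number of levels is $O(1/\epsilon)$. Therefore
\begin{equation}\label{cost}
\sum_\fa\pi_\fa(\alpha_\fa+\rho)(\alpha'_\fa+\rho)|I_\fa|\lesssim\log\Delta .
\end{equation}
At a point with atom $\fa$ and level $\tau$ we have $\pi_\fa k_\fa\ge\tau$. After $I$ has been processed, the restriction of $|f|$ to the points of level $\tau$ is $(L\tau,\rho)$-spread on $I$.

Carry out this construction for $f$ and for $g$, separately for each of the numbers $\rho_1=1/\Delta$ and $\rho_{\iota+1}=(\rho_\iota/\Delta)^{100}$, $\iota<\iota_0$. Here $\iota_0=O(\epsilon^{-2})$ exceeds the square of the number of levels. Atoms of $g$ are denoted $\fb$. The \emph{state} of a point at $I$, for $f$ or for $g$, is the vector of its $\iota_0$ levels after $I$ has been processed. States only increase, they change $O(1)$ times, and atoms change only when states do.

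\subsubsection{Generations}
A \emph{tree} is a convex family of dyadic intervals with a largest element, its top. We partition the dyadic subintervals of $I_0$ into trees, starting with the top $I_0$ of generation $0$. Below a top $I'$, the tops of the next generation are the maximal $I$ in which the points whose state differs from their state at $I'$ carry mass more than $\Delta^{-30}|I|$. Mass is measured by $|f|$ for the states of $f$ and by $|g|$ for those of $g$. The total length of all tops is $\lesssim\Delta^{30}$. We declare the tops of generation $K=\lceil\Delta^{31}\rceil$ exceptional.

We also set
\[
\mathcal W_f(x)=\sum_\fa\pi_\fa1_{I_\fa}(x)\,\E_t\big[M(1_{A_\fa+t}+\rho)(0)\,(1_{A'_\fa+t}+\rho)(ax)\big],
\]
where the sum is over all $\iota_0$ constructions, each with its own $\rho$. Define $\mathcal W_g$ in the same way, but with $M$ applied to the second factor. By \eqref{cost} and the $L\log L$ inequality, both functions have integral $\lesssim\log^2\Delta$. We declare exceptional the maximal intervals on which either has average larger than $L$. Let $\D_*$ be the tree of intervals which are not contained in an exceptional one.

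Let $M_\delta$ be the maximal operator over intervals of length at least $\delta$. For $x\in I\in\D_*$ and every $v$ we then have
\begin{equation}\label{row}
\begin{aligned}
\sum_{I_\fa\supset I}\pi_\fa\,\E_t\big[M_{|I|}(1_{A_\fa+t}+\rho)(v-ax)\,(1_{A'_\fa+t}+\rho)(v)\big]&\lesssim L,\\
\sum_{I_\fb\supset I}\pi_\fb\,\E_{t'}\big[(1_{A_\fb+t'}+\rho)(v)\,M_{|I|}(1_{A'_\fb+t'}+\rho)(v+bx)\big]&\lesssim L .
\end{aligned}
\end{equation}

\subsubsection{Components}
A point is \emph{stable} in a generation if its state is the same at all intervals of that generation which contain it. Let $f^\circ_e$ be the restriction of $f$ to the points which are not stable in generation $e$. By the stopping rule,
\begin{equation}\label{left}
\avg_I|f^\circ_e|\le2\Delta^{-30}\quad\text{for all $I$ of generation }e .
\end{equation}
Fix a state. The generations $e<K$ in which a given point is stable with this state form an interval of integers. Write it as the union of its maximal dyadic subintervals. Let $f_{d,i}$ be the restriction of $f$ to the points for which $[2^di,2^d(i+1))$ is one of them. Then $\sum_i|f_{d,i}|\le2|f|$. On a top of generation $e$ we have
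\[
f=f_e^\circ+\sum_{\text{states}}\ \sum_{d\lesssim\log\Delta}f_{d,\lfloor e/2^d\rfloor},
\]
and likewise for $g$. We use this identity in $\Lambda_I$ for all $I$ in the tree of that top. It may fail outside the top. But the pairs belonging to $I$ are at distance $\gtrsim L\ell$ from that region, so the Gaussian tails produce a total error $\lesssim\Delta^{O(1)}e^{-L}$.

Fix a state for $f$, a state for $g$, and scales $d\le d'$ for $f$ and $g$; the opposite order is symmetric. By the pigeonhole principle there are $\iota<\iota'$ such that the levels in constructions $\iota$ and $\iota'$ agree, for $f$ and for $g$ simultaneously. Put $\rho=\rho_\iota$ and $\rho'=\rho_{\iota'}$. Split the components according to their atoms in construction $\iota$:
\[
f_{d,i}=\sum_\fa\pi_\fa k_\fa\tilde f_{\fa,i},\qquad g_{d',i'}=\sum_\fb\pi_\fb k_\fb\tilde g_{\fb,i'} .
\]
Let $X_i$ be the set of $I\in\D_*$ with generation in $[2^di,2^d(i+1))$. Define $X'_{i'}$ in the same way with $d'$. By the choice of $\iota$ and $\iota'$,
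\begin{equation}\label{spread}
|\tilde f_{\fa,i}|\le\Delta,\quad\text{and}\quad|\tilde f_{\fa,i}|\text{ is $(L,\rho')$-spread on each }I\in X_i .
\end{equation}
The same holds for $\tilde g_{\fb,i'}$ on $X'_{i'}$. In $\Lambda_I$ we need only the atoms with $I_\fa,I_\fb\supset I$, since the other terms vanish on the top of the tree containing $I$.

\subsection{Tree Estimates}
Fix $\fa,\fb$ and translations $t,t'$, and let $\D'=\{I\in\D_*:I\subset I_\fa\cap I_\fb\}$. Consider the sets
\[
S_0=A_\fa+t,\qquad S_1=(A'_\fa+t)\cap(A_\fb+t'),\qquad S_2=A'_\fb+t',
\]
and the $1$-periodic weights
\[
u_0=1_{S_0}+\rho,\qquad u_1=(1_{A'_\fa+t}+\rho)(1_{A_\fb+t'}+\rho),\qquad u_2=1_{S_2}+\rho .
\]
Let $F_i,G_{i'},H$ be the kernels of $\tilde f_{\fa,i},\tilde g_{\fb,i'},h$, with each variable $v_j$ restricted to $S_j$. By the definition of $k_\fa$ and $k_\fb$, the sum we must bound is at most
\begin{equation}\label{sum}
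\sum_{\fa,\fb}\pi_\fa\pi_\fb\,\E_{t,t'}\sum_{I\in\D'}\Lambda_I(F_i,G_{i'},H),
\end{equation}
where $i$ and $i'$ are determined by $I\in X_i\cap X'_{i'}$.

\subsubsection{Cutoffs}
For a set $X$ of dyadic intervals, let $\partial X$ consist of those $J\in X$ whose parent, or a child, or a neighbor of equal length is not in $X$. If $X$ is a tree, then
\begin{equation}\label{per}
\sum_{J\in\partial X,\ J\subset J_0}|J|\lesssim|J_0|\qquad\text{for every dyadic }J_0 .
\end{equation}
Indeed, apart from $O(1)$ intervals of each length, each such $J$ either is the parent of a maximal interval in $J_0$ that is not in $X$, or is adjacent to one and no longer than it. The same bound holds for unions of trees with disjoint tops, such as $X_i$.

Take the union of the intervals of length $2^{-k}$ in $X$, and remove the points within $2^{-k}/8$ of its complement. Mollify the characteristic function of what remains at scale $2^{-k}/32$, and call the result $\theta_{X,k}$. Set
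\[
\theta_X(y,\ell)=\sum_k\beta_k(\ell)\theta_{X,k}(y).
\]
These cutoffs are superadditive over disjoint sets $X$. Their derivatives vanish unless $y$ is within $O(L\ell)$ of an interval of $\partial X$ of length comparable to $L\ell$. We write $1_{\partial X}$ for the indicator of this last condition.

For each $j$, partition a dyadic grid on $\R/\Z$ into trees $Y$, starting a new tree whenever the average of $u_j$ differs from its average on the current top by a factor larger than $2$. Let $\partial_j$ be the union of the sets $\partial Y$. We claim that
\begin{equation}\label{ent}
\sum_{J\in\partial_j,\ J\subset J_0}\int_Ju_j\lesssim\log\Delta\int_{J_0}u_j .
\end{equation}
Indeed, $y'\log(y'/y)-y'+y\gtrsim y'$ when $y'/y\notin[1/2,2]$. Telescoping the entropy $\int u_j\log u_j$ and using $\rho^2\le u_j\le4$ gives the bound for the tops. Then \eqref{per} gives \eqref{ent}.

We translate these three grids independently at random. At the cost of a factor $8$, we may then count in $\Lambda_I$ only those $p$ for which each $p_j$ lies in the middle half of its dyadic interval of length $|I|$.

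\subsubsection{Size Restrictions}
Fix trees $Y_0,Y_1,Y_2$, and let $y_0,y_1,y_2$ be the averages of the weights on their tops. Put $\theta=\prod_j\theta_{Y_j}(p_j,\ell)$, and evaluate $\theta_{X_i\cap\D'}$ at $x=(p_1-p_0)/a$. Let $e_i$ be $\Delta\rho'$ plus the average of $|F_i|$ over a square of side $CL\ell$ centered at $(p_0,p_1)$. Define $e'_{i'}$ similarly from $G_{i'}$. On the support of $\theta\,\theta_{X_i\cap\D'}$, and for $|\nu(p)|\le L^{1/2}\ell$, we have
\begin{equation}\label{norms}
\begin{gathered}
\|F_i\|_q^2\lesssim L^{O(1)}\min(y_0y_1,e_i),\qquad\|G_{i'}\|_q^2\lesssim L^{O(1)}\min(y_1y_2,e'_{i'}),\\
\|H\|_2^2\lesssim L^{O(1)}y_2y_0 .
\end{gathered}
\end{equation}
The last two bounds also hold on the support of $\theta\,\theta_{X'_{i'}\cap\D'}$, and the last one on that of $\theta\,\theta_{\D'}$.

To see this, restrict each $\tilde\mu_j$ to an interval of length $cL\ell$ around $p_j$. This causes an error $O(\Delta e^{-L})$. On this interval $\tilde\mu_j$ is at most $O(L)$ times normalized Lebesgue measure, and $S_j$ has density $\lesssim y_j$. The functions $\tilde f_{\fa,i}$ and $\tilde g_{\fb,i'}$ are evaluated only on intervals where \eqref{spread} applies. Now use Lemma \ref{C4} and $\Delta\rho'\le\rho^3$.

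\subsubsection{Telescoping}
Divide $F_i$, $G_{i'}$, $H$ by $L^{O(1)}$ times $(y_0y_1)^{1/2}$, $(y_1y_2)^{1/2}$, $(y_2y_0)^{1/2}$ respectively, so that Lemma \ref{Bell}(b) applies. For the rest of this paragraph the same letters denote the normalized kernels. We integrate in $s$ and in $p\in\R^3/\Z(1,1,1)$. By Lemma \ref{Bell}(a), the contribution of $(Y_0,Y_1,Y_2)$ to $\sum_I\Lambda_I$ is at most $L^{O(1)}y_0y_1y_2$ times the sum over $j$ of
\[
\sum_i\int\theta\,\theta_{X_i\cap\D'}\,\mathcal N\,\mathcal L_j\mathcal B_j(F_i,G_{i'},H).
\]
Here $X_i\subset X'_{i'}$. Since $\mathcal L_j\mathcal B_j\ge0$ and the cutoffs are superadditive, this is at most
\begin{align*}
&\sum_i\int\theta\,\theta_{X_i\cap\D'}\,\mathcal N\,\mathcal L_j\big[\mathcal B_j(F_i,G_{i'},H)-\mathcal B_j(0,G_{i'},H)\big]\\
&+\sum_{i'}\int\theta\,\theta_{X'_{i'}\cap\D'}\,\mathcal N\,\mathcal L_j\big[\mathcal B_j(0,G_{i'},H)-\mathcal B_j(0,0,H)\big]
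+\int\theta\,\theta_{\D'}\,\mathcal N\,\mathcal L_j\mathcal B_j(0,0,H).
\end{align*}
Integrate by parts. Since $\mathcal L_j^*\mathcal N=0$, only terms with a derivative on a cutoff survive. The region $|\nu|>L^{1/2}\ell$ carries a factor $e^{-L^{1/2}}$. By \eqref{cost}, \eqref{row}, \eqref{per}, and \eqref{ent} everything else is polynomial, so its total contribution to \eqref{sum} is $O(1)$.

Elsewhere we use Lemma \ref{Bell}(b) and \eqref{norms}, and we sum over $Y_0,Y_1,Y_2$. Let $\bar u_j$ be the average of $u_j$ over an interval of length $CL\ell$ centered at $p_j$. Let
\[
b_j=\sum_{J\in\partial_j,\ |J|\approx L\ell}(\avg_Ju_j)\,1_{CJ}(p_j).
\]
With $p=p(u,x)$, we obtain
\begin{equation}\label{star}
\begin{aligned}
\sum_{I\in\D'}\Lambda_I\lesssim L^{O(1)}\int_0^1\!\!\iint\Big(&b_0\bar u_1\bar u_2+\bar u_0b_1\bar u_2+\bar u_0\bar u_1b_2+1_{\partial\D'}\bar u_0\bar u_1\bar u_2\\
&+\sum_i1_{\partial X_i}e_i\bar u_2+\sum_{i'}1_{\partial X'_{i'}}\bar u_0e'_{i'}\Big)\,dx\,\frac{d\ell}\ell\,du .
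\end{aligned}
\end{equation}
The integral is over those $(x,\ell)$ for which $x$ lies in an interval of $\D'$ of length comparable to $L\ell$.

\subsection{Synthesis}
We insert \eqref{star} into \eqref{sum} and show that each term contributes $L^{O(1)}$. By \eqref{row}, summing over $\fb$ and averaging in $t'$ replaces $\bar u_1\bar u_2$ by $O(L)$ times the local average of $1_{A'_\fa+t}+\rho$. The symmetric statement holds for $\fa$. We shall also use the following consequence of the John--Nirenberg inequality. If a family $\partial$ of subintervals of $I'$ satisfies \eqref{per}, and $w\ge0$ is polynomially bounded, then for any fixed $C'$
\begin{equation}\label{JN}
\sum_{I\in\partial}\int_{CI}w\lesssim\log\Delta\int_{CI'}w+\Delta^{-C'}|I'| .
\end{equation}

\emph{The terms with $b_0$ and $b_2$.} The family $\partial_0$ does not depend on $\fb$ or $t'$. Sum over these first. Integrating over $x\in I_\fa$ then gives a factor $(\alpha'_\fa+\rho)|I_\fa|$. Integrating in $u$ and $\ell$ gives a factor $(\alpha_\fa+\rho)\log\Delta$, by \eqref{ent}. Now use \eqref{cost}. The term with $b_2$ is symmetric.

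\emph{The term with $b_1$.} Fix $x$, and let $\delta$ be the length of the smallest interval of $\D_*$ containing $x$. Let $\mathsf n(v)$ count the intervals of $\partial_1$ containing $v$. The integral in $u$ and $\ell$ is
\[
\lesssim\int_0^1\mathsf n(v)\,u_1(v)\,M_\delta u_0(v-ax)\,M_\delta u_2(v+bx)\,dv .
\]
By \eqref{ent} and the dyadic John--Nirenberg inequality for the measure $u_1\,dv$, the function $\mathsf n/\log\Delta$ is exponentially integrable. The product of the two maximal functions lies between $\rho^2$ and $4$. So we may replace $\mathsf n$ by $O(\log^2\Delta)$. For fixed $v$, the sum over $\fa,\fb$ and the average in $t,t'$ now factor, and \eqref{row} bounds them by $O(L^2)$.

\emph{The term with $\partial\D'$.} An interval of $\partial\D'$ either lies in $\partial\D_*$, or touches an endpoint of $I_\fa$ or of $I_\fb$. In the first case use both lines of \eqref{row} and then \eqref{per}. In the second case, say for $I_\fa$, sum over $\fb$ first. The average in $t$ then gives the local average of
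\[
w(x)=\E_t\big[(1_{A_\fa+t}+\rho)(0)\,(1_{A'_\fa+t}+\rho)(ax)\big].
\]
The integral of $w$ over $CI_\fa$ is $\lesssim(\alpha_\fa+\rho)(\alpha'_\fa+\rho)|I_\fa|$. Apply \eqref{JN} and \eqref{cost}.

\emph{The terms with $e_i$ and $e'_{i'}$.} The summand $\Delta\rho'$ in $e_i$ is at most $\Delta\rho'\rho^{-3}\bar u_0\bar u_1$. By \eqref{row} and \eqref{per} it contributes $\lesssim L^{O(1)}K\Delta\rho'\rho^{-3}\lesssim1$. For the rest of $e_i$, sum over $\fb$ first. Averaging in $t$ restores the factor $k_\fa$, and summing over $\fa$ restores $|f_{d,i}|$. By \eqref{JN}, the total is
\[
\lesssim L^{O(1)}\sum_i\sum_{I\in\partial X_i}\int_{CI}|f_{d,i}|\lesssim L^{O(1)}\Big(1+\sum_i\int_{I_0}|f_{d,i}|\Big)\lesssim L^{O(1)} .
\]
The term with $e'_{i'}$ is symmetric. Summing over the $O(1)$ pairs of states and the $O(\log^2\Delta)$ pairs $(d,d')$ gives $\Delta^{O(\epsilon)}$.

\emph{The unstable points.} It remains to treat $\Lambda_I(f^\circ_e,g,h)$, $\Lambda_I(f,g^\circ_e,h)$, and $\Lambda_I(f^\circ_e,g^\circ_e,h)$, where $e$ is the generation of $I$. On the support of the cutoff for generation $e$, \eqref{left} and Schur's test show that the kernel of $f^\circ_e$ has operator norm $\lesssim L^{O(1)}\Delta^{-30}$. Its squared Hilbert--Schmidt norm is $\lesssim L^{O(1)}\Delta^{-29}$. Since $q>3$,
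\[
\|\Delta^3f^\circ_e\|_q^2\lesssim L^{O(1)}\Delta^{-33}\le L^{O(1)}/K .
\]
The same holds for $g^\circ_e$, while the kernels of $f/\Delta$ and $g/\Delta$ have norm at most $1$. Repeat the telescoping argument for these normalized kernels, with constant weights $u_j$ and with the single generations in place of the $X_i$. By \eqref{per} each generation costs $L^{O(1)}/K$, and the remaining terms cost $L^{O(1)}$. So the unstable points contribute $\lesssim L^{O(1)}\Delta^{-2}$.

This proves Proposition \ref{Dy}, hence Theorem \ref{BT}, and with it Theorem \ref{MT}. \qed

\end{document}
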